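\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}

\theoremstyle{remark}
\newtheorem{notation}{Notation}

\begin{document}

\title{Primitive divisors of linear recurrences of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first $N$ terms of a Lucas sequence have at least $N-30$ primitive
divisors between them. For recurrences of higher order, the best general
lower bound has been Shparlinski's, of order $N/\log N$. We prove a bound of
order $N$ for every simple non-degenerate recurrence. If the quotients of the
roots generate a torsion-free group, all but $O(N^{1-c})$ of the first $N$
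terms can be matched with distinct primes dividing them.
\end{abstract}

\maketitle

\section{Introduction}

Let $r\geq 2$, and let $\al_{1},\dots,\al_{r}$ and $c_{1},\dots,c_{r}$ be
non-zero algebraic numbers such that no quotient $\al_{i}/\al_{j}$ with
$i\neq j$ is a root of unity. Suppose that
\[
u_{n}=c_{1}\al_{1}^{n}+\dots+c_{r}\al_{r}^{n}
\]
is a rational integer for all $n\geq 1$. We call $(u_{n})$ a {\it simple
non-degenerate recurrence} of order $r$. We write $\Gamma$ for the group
generated by the $\al_{i}/\al_{j}$, and $w$ for the number of roots of unity
in $\Gamma$. For example, $w=1$ when $r=2$, when the $\al_{i}$ are positive,
and for the Tribonacci sequence.

In this paper a {\it primitive divisor} of a non-zero term is a prime dividing
that term and no earlier non-zero term. We let $\omega_{u}(N)$ be the total
number of primitive divisors of $u_{1},\dots,u_{N}$. If $S$ is a set of
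primes, a non-zero integer is an {\it $S$-unit} when all its prime factors lie
in $S$. The greatest prime factor of $m$ is denoted by $P(m)$, with
$P(0)=P(\pm1)=1$.

Voutier \cite{Vou} conjectured, and Bilu, Hanrot and Voutier \cite{BHV}
proved, that every term of a Lucas sequence after the thirtieth has a
primitive divisor. For these sequences, then, $\omega_{u}(N)\geq N-30$, and at
most $|S|+30$ terms are $S$-units. Stewart \cite{Ste1} proved that
$P(u_{n})/n\to\infty$ for them, as Erd\H{o}s had conjectured for $2^{n}-1$,
and Jaswal \cite{Jas} has shown that $P(u_{n})>n^{3/2-\varepsilon}$ for almost
all $n$.

These results rest on the cyclotomic factorization of Lucas numbers, and much
less is known without it. P\'{o}lya \cite{Pol} proved that
$\omega_{u}(N)\to\infty$, and in 1987 Shparlinski \cite{Shp} obtained
$\omega_{u}(N)\gg N/\log N$. To our knowledge this has been improved only
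under additional hypotheses; see \cite[Chapter 6]{EPSW} for a survey. For
$r=2$, Murty, S\'{e}guin and Stewart \cite{MSS} showed that
$\omega_{u}(N)\geq(1-1/\sqrt{2}-o(1))N$, and Stewart \cite{Ste2} showed that
$P(u_{n})/n\to\infty$ on a set of density one. For general $r$, the theory of
unit equations \cite{ESS} bounds the number of terms which are $S$-units by an
exponential function of $|S|$.

We show that, for $w=1$ and any order, the counts which hold for Lucas
sequences remain asymptotically true.

\begin{theorem}
\label{thm:main}
Let $(u_{n})$ be a simple non-degenerate recurrence. There are positive
constants $c$ and $C$, depending only on the sequence, with the following
properties.

{\rm (i)} Let $S$ be a finite non-empty set of primes and let $2\leq M\leq N$.
The number of $n\in[M,N]$ for which $u_{n}$ is an $S$-unit is at most
\[
w|S|+C\,\frac{N}{M}\,(\log N)^{3}\,|S|^{1-c}.
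\]

{\rm (ii)} To all but at most $CN^{1-c}$ of the $n\leq N$ with $u_{n}\neq0$ we
can assign a prime dividing $u_{n}$, using no prime more than $w$ times.
Moreover,
\[
\omega_{u}(N)\geq N/w-CN^{1-c}.
\]

{\rm (iii)} If $\psi(n)\to\infty$, then $P(u_{n})>n\log n/\psi(n)$ for all $n$
outside a set of density zero.
\end{theorem}

Part (iii) establishes the analogue of Erd\H{o}s's conjecture for almost all
terms, in every order. The theorem falls short of showing that a given term
has a primitive divisor, because the prime assigned to $u_{n}$ may also divide
an earlier term. That question seems to be open even for $2^{n}-3$. Nor do we
treat repeated roots. The following statement would be a consequence of a full
primitive divisor theorem, and Theorem~\ref{thm:main} is evidence for it.

\begin{conjecture}
If $w=1$, then at most $|S|+O(1)$ terms of $(u_{n})$ are $S$-units, where the
implied constant depends only on the sequence.
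\end{conjecture}

The product of the first $N$ terms has logarithm of order $N^{2}$, and one
prime contributes $O(N\log N)$ to this logarithm. This explains the bound
$N/\log N$. We prove that most primes make a negligible contribution once a
single term is left out. A prime for which this fails brings a point of a
fixed finitely generated group close to a subvariety of codimension two in a
torus. Such points were studied with the Subspace Theorem by Bugeaud, Corvaja
and Zannier \cite{BCZ,CZ} and by Levin \cite{Lev}, and we owe to them the use
of polynomials vanishing in codimension two. The quantitative version in
\cite{Nou} depends exponentially on the parameter which measures closeness,
whereas we need polynomial dependence. We obtain it by a gap argument in the
spirit of Mumford, combined with a theorem of R\'{e}mond.

The tools we quote are collected in \S~2. In \S~3 we choose a factor of
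$u_{n}$ and estimate its size. The count of exceptional primes occupies \S~4,
and in \S~5 we verify its geometric hypothesis for the systems of equations
that concern us. Theorem~\ref{thm:main} is proved in \S~6.

\section{Preliminary Lemmas}

\begin{notation}
Let $K$ be a number field of degree $d$. We normalize its absolute values so
that the product formula holds and
\[
h(z_{1},\dots,z_{k})=\sum_{v}\log\max(1,|z_{1}|_{v},\dots,|z_{k}|_{v})
\]
is the absolute logarithmic height. The height of a polynomial, a matrix or a
linear system is the height of the list of all its coefficients. For a prime
ideal $\p$ we put $\lambda_{\p}(z)=-\log|z|_{\p}$. If $z\neq0$, then
$\lambda_{\p}(z)\leq h(z)$. If $\lambda_{\p}(z)>0$, then
$\lambda_{\p}(z)\geq(\log2)/d$. For an integer vector, $|a|$ is the maximum
norm.
\end{notation}

\begin{lemma}
\label{lem:ess}
Let $\Omega$ be a field of characteristic zero.

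{\rm (i)} Let $b_{1},\dots,b_{k}\in\Omega^{*}$. The number of solutions of
$b_{1}X_{1}+\dots+b_{k}X_{k}=1$ which have no vanishing subsum and lie in a
given subgroup of $(\Omega^{*})^{k}$ of rank $\rho$ is bounded in terms of $k$
and $\rho$.

{\rm (ii)} The number of zeros of a simple non-degenerate recurrence over
$\Omega$ is bounded in terms of its order.
\end{lemma}

\begin{proof}
See Theorems 1.1 and 1.2 of Evertse, Schlickewei and Schmidt \cite{ESS}.
\end{proof}

\begin{lemma}
\label{lem:remond}
Let $G$ be a non-zero polynomial over $\overline{\Q}$ in $n$ variables, of
degree at most $L$, where $L\geq2$. The zeros of $G$ in a subgroup of
$\Gm^{n}(\overline{\Q})$ of rank $\rho$ are covered by at most $L^{c(n,\rho)}$
translates of subtori on which $G$ vanishes identically.
\end{lemma}

\begin{proof}
Apply R\'{e}mond's quantitative Mordell--Lang theorem for tori \cite{Rem} to
each component of the hypersurface $G=0$.
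\end{proof}

\begin{lemma}
\label{lem:kollar}
Let $\phi_{0},\dots,\phi_{l}$ be polynomials in $m$ variables of degree at most
$\delta$, where $\delta\geq3$, and put $\mu=\delta^{m}$. If a polynomial $G$
vanishes at their common zeros over an algebraic closure, then
$G^{\mu}=\sum A_{i}\phi_{i}$ with $\deg A_{i}\leq2\mu(1+\deg G)$.
\end{lemma}

\begin{proof}
This follows from Koll\'{a}r's effective Nullstellensatz
\cite[Corollary 1.7]{Kol}.
\end{proof}

\begin{lemma}
\label{lem:linear}
{\rm (i)} A consistent linear system over $K$ of height at most $h$, with at
most $k$ unknowns, has a solution over $K$ of height at most $k(h+\log k)$.

{\rm (ii)} A homogeneous linear system over $K$ of height at most $h$, with
$m$ equations and $k\geq2m$ unknowns, has a non-zero solution over $K$ of
height at most $(2m/k)(h+\log k)+c(K)$.
\end{lemma}

\begin{proof}
Part (i) is Cramer's rule. Part (ii) is Siegel's lemma in the form of Bombieri
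and Vaaler \cite{BV}, with one coordinate of the solution scaled to $1$.
\end{proof}

The next lemma is a determinant estimate of the kind used by Shparlinski.

\begin{lemma}
\label{lem:space}
Let $v_{n}=b_{1}\theta_{1}^{n}+\dots+b_{k}\theta_{k}^{n}$, where $k\geq2$, the
$b_{i}$ and $\theta_{i}$ lie in $K^{*}$, and no $\theta_{i}/\theta_{j}$ with
$i\neq j$ is a root of unity. For a place $v$ put
$A_{v}=\max_{i}|\theta_{i}|_{v}$. Then, uniformly in $v$ and $t>0$,
\[
\#\{1\leq n\leq N:\ |v_{n}|_{v}\leq e^{-t}A_{v}^{n}\}\ll1+N/t .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ess}(ii), there is an $R$ such that no hyperplane through
the origin contains the vectors $(\theta_{1}^{n},\dots,\theta_{k}^{n})$ for $R$
values of $n$. Suppose that $R$ of the indices being counted lie in an
interval of length $H$. Among them are $n_{1},\dots,n_{k}$ for which the
matrix $(\theta_{i}^{n_{j}-n_{1}})$ is invertible. Its inverse has height
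$O(H)$ and expresses each $b_{i}\theta_{i}^{n_{1}}$ in terms of
$v_{n_{1}},\dots,v_{n_{k}}$. Hence
$A_{v}^{n_{1}}\leq e^{O(H)-t}A_{v}^{n_{1}}$, and so $H\gg t$. The lemma
follows.
\end{proof}

\section{A Factor of $u_{n}$}

We assume that $w=1$ in this section and in \S~5. Choose a basis
$\be_{1},\dots,\be_{g}$ of $\Gamma$, put $T=\Gm^{g}$, and let
$Q=(\be_{1},\dots,\be_{g})\in T$. No power $Q^{m}$ with $m\neq0$ lies in a
proper algebraic subgroup of $T$. We have $u_{n}=\al_{1}^{n}F(Q^{n})$ for a
Laurent polynomial $F$ with $r$ terms. Fix an irreducible factor $f$ of $F$ in
the ring of Laurent polynomials over $\overline{\Q}$, and let $D\subset T$ be
its zero set.

If the Newton polytope of $f$ is a segment, we may take $f=\chi-\ga$, where
$\chi$ is a primitive character of $T$. Then $f(Q^{n})=\be^{n}-\ga$, and
$\be=\chi(Q)$ is not a root of unity. So there are three cases.

\smallskip
{\it Case I.} The Newton polytope of $f$ has dimension at least two.

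{\it Case II.} $f=\chi-\ga$, and $\be,\ga$ are multiplicatively independent.

{\it Case III.} $f=\chi-\ga$, and $\be,\ga$ are multiplicatively dependent.
\smallskip

In Case III we can write $\be=\theta^{l}$ and $\ga=\zeta\theta^{k}$, where
$l\geq1$, $(k,l)=1$, and $\zeta$ is a root of unity, of order $q$ say.

Let $K$ be a finite Galois extension of $\Q$ containing all these numbers and
the coefficients of $f$. Let $\Sigma$ be a finite Galois-stable set of places
containing the infinite places, the ramified places and those above $2$. We
take it so large that the $\al_{i}$, the non-zero coefficients of $f$ and
$F/f$, and in Case III the number $q$, are $\Sigma$-units. From now on $\p$
denotes a prime ideal outside $\Sigma$. If $\lambda_{\p}(f(Q^{n}))>0$, then
$\p$ divides $u_{n}$.

We consider only $n\geq n_{0}$, where $n_{0}$ is a large constant. In
particular $f(Q^{n})\neq0$. In Cases I and II we put
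\[
\nu_{\p}(n)=\lambda_{\p}(f(Q^{n})).
\]
In Case III we keep only the primitive part, as in Schinzel's work \cite{Sch}.
Put $E=ln-k$, so that $f(Q^{n})=\theta^{k}(\theta^{E}-\zeta)$. Let $V_{n}$ be
the product of $\theta-\eta$ over the roots of unity $\eta$ of order $Eq$ with
$\eta^{E}=\zeta$. We put $\nu_{\p}(n)=\lambda_{\p}(V_{n})$ if $\p\nmid E$, and
$\nu_{\p}(n)=0$ otherwise.

In every case $0\leq\nu_{\p}(n)\leq\lambda_{\p}(f(Q^{n}))$. We write
$\nu(n)=\sum_{\p}\nu_{\p}(n)$.

\begin{lemma}
\label{lem:weights}
Let $2\leq M\leq N$.

{\rm (i)} We have $\nu(n)\gg M/\log N$ for all but $O(N/M)$ of the
$n\in[M,N]$.

{\rm (ii)} We have $\sum_{n_{0}\leq n\leq N}\nu_{\p}(n)\ll N\log N$, uniformly
in $\p$.

{\rm (iii)} In Case III, if $\nu_{\p}(n)>0$, then $\be$ has order
$(ln-k)q/(q,l)$ modulo $\p$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:space} to $v_{n}=f(Q^{n})$. Here $A_{\p}=1$, so
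$O(1+N/t)$ indices satisfy $\nu_{\p}(n)\geq t$. A non-zero value of
$\nu_{\p}(n)$ lies between $(\log2)/d$ and $O(N)$. Summing over dyadic ranges
gives (ii).

For (i) in Cases I and II, put $h_{0}=\sum_{v\in\Sigma}\log A_{v}$. This is the
projective height of the roots of $(v_{n})$, and it is positive by
non-degeneracy. Take $t=h_{0}M/(2|\Sigma|)$ at each $v\in\Sigma$. For all but
$O(N/M)$ indices, the product formula then gives
\[
\nu(n)=\sum_{v\in\Sigma}\log|f(Q^{n})|_{v}\geq h_{0}n-h_{0}M/2\geq h_{0}M/2 .
\]

Now consider Case III. For $(j,q)=1$, let $\zeta_{j}$ be the power of $\zeta$
with $\zeta_{j}^{j}=\zeta$. A solution of $\eta^{E}=\zeta$ has order less than
$Eq$ exactly when $\eta^{E/j}=\zeta_{j}$ for some prime $j$ dividing $E$ but
not $q$. So, with $\mu$ denoting the M\"{o}bius function,
\[
V_{n}=\prod_{j\mid E,\ (j,q)=1}\bigl(\theta^{E/j}-\zeta_{j}\bigr)^{\mu(j)} .
\]
For $v\in\Sigma$ and $m\geq1$ we have
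\[
\log|\theta^{m}-\zeta_{j}|_{v}=m\log\max(1,|\theta|_{v})+O(\log2m).
\]
This is elementary at finite places, and at infinite places it follows from
lower bounds for linear forms in logarithms \cite{BW}. Therefore
\[
\sum_{\p}\lambda_{\p}(V_{n})\geq\varphi(E)h(\theta)-O(E^{1/2}).
\]
The number $V_{n}$ divides the cyclotomic value $\Phi_{Eq}(\theta)$. Suppose
that $\p$ divides both $E$ and this value, and let $p$ be the prime below
$\p$. Then $\theta^{Eq/p}\equiv1\bmod\p$. As $p$ is odd and unramified, $\p$
divides $(\theta^{Eq}-1)/(\theta^{Eq/p}-1)$ exactly once. Thus the primes
dividing $E$ contribute at most $\log E$ to the last sum, and
$\nu(n)\gg n/\log n$. This proves (i).

Finally, if $\nu_{\p}(n)>0$, then $\p$ divides $\Phi_{Eq}(\theta)$ but not
$Eq$, so $\theta$ has order $Eq$ modulo $\p$. Since $\be=\theta^{l}$ and
$(E,l)=1$, we obtain (iii).
\end{proof}

\section{The Counting Argument}

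This section is independent of the previous one. We fix a number field $K$, a
finite set $\Sigma$ of places containing the infinite ones, and a point
$Q\in T=\Gm^{g}$ whose coordinates are multiplicatively independent
$\Sigma$-units. We also fix Laurent polynomials $f_{1},\dots,f_{l}$ over $K$
in the variables
\[
x\in\Gm^{k},\qquad y=(y_{1},\dots,y_{s})\in T^{s},
\]
where $k=0$ is allowed. For $a\in\Z^{s}$ we write
$Q^{a}=(Q^{a_{1}},\dots,Q^{a_{s}})$.

Let $a+\Lambda$ be a coset of a subgroup $\Lambda$ of $\Z^{s}$ with basis
$b_{1},\dots,b_{e}$, where $e\geq0$. We substitute
\begin{equation}
\label{eq:subst}
y_{j}=Q^{a_{j}}z_{1}^{b_{1j}}\dotsm z_{e}^{b_{ej}},\qquad
z=(z_{1},\dots,z_{e})\in T^{e}.
\end{equation}
Let $Z$ be the Zariski closure of the set of $z\in T^{e}$ for which
$f_{1}=\dots=f_{l}=0$ has a solution $x\in\Gm^{k}(\overline{\Q})$. We call the
coset {\it thin} if $Z$ is empty or has codimension at least two. This does not
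depend on the base point or the basis, and it is unaffected by passing to a
subgroup of finite index in $\Lambda$. A point of $\Z^{s}$ is {\it ordinary}
if every coset containing it is thin.

Let $B,H\geq2$. We say that $\p\notin\Sigma$ {\it belongs to} $a\in\Z^{s}$ if
$a$ is ordinary, $|a|\leq H$, and there is a point $\xi\in\Gm^{k}(K)$, with
coordinates which are units at $\p$, such that
\[
\lambda_{\p}\bigl(f_{i}(\xi,Q^{a})\bigr)\geq H/B\qquad(1\leq i\leq l).
\]

\begin{theorem}
\label{thm:count}
At most $B^{C_{0}}$ prime ideals belong to points of $\Z^{s}$. Here $C_{0}$
depends on the fixed data, but not on $B$ or $H$.
\end{theorem}

We write $X\prec Y$ for $X\leq B^{O(1)}Y$. We prove the following assertion by
induction on $e$: {\it if $\Lambda$ has a basis $b_{1},\dots,b_{e}$ with all
$|b_{i}|\leq B$, then the number of prime ideals belonging to points of a given
coset of $\Lambda$ is $\prec1$.} The case $\Lambda=\Z^{s}$ is the theorem.

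We may suppose that the coset is thin and that its base point $a$ satisfies
$|a|\leq H$. All estimates below are uniform in such base points. Put $n=ge$.
For $t\in\Z^{e}$, the point $a(t)=a+\sum t_{i}b_{i}$ corresponds under
(\ref{eq:subst}) to
\[
z(t)=(Q^{t_{1}},\dots,Q^{t_{e}})\in\Gm^{n}.
\]

\subsection{Eliminating the Variable $x$}

Make the substitution (\ref{eq:subst}) in $f_{1},\dots,f_{l}$ and multiply by
monomials, to obtain polynomials $\phi_{1},\dots,\phi_{l}$ in $(x,z)$. Introduce
one more variable $x_{0}$ and put $\phi_{0}=1-x_{0}\Pi$, where $\Pi$ is the
product of all the coordinates of $x$ and $z$. The $\phi_{i}$ have height
$O(H)$ and degree at most $\delta$, for an integer $\delta$ with
$3\leq\delta\ll B$ which does not depend on $a$. Put $\mu=\delta^{k+n+1}$, so
that $\mu\prec1$. We identify $Z$ with its closure in affine $n$-space. It is
then the closure of the projection of the common zero set of the $\phi_{i}$.

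\begin{lemma}
\label{lem:small}
Suppose that $G\in K[z]$ vanishes on $Z$, and that $\deg G\prec1$ and
$h(G)\prec H$. Then there is a set of $\prec1$ prime ideals such that, whenever
$\p$ is outside this set and belongs to $a(t)$,
\[
\lambda_{\p}\bigl(G(z(t))\bigr)\geq\frac{H}{2B\mu}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:kollar} gives an identity $G^{\mu}=\sum A_{i}\phi_{i}$ with
$\deg A_{i}\prec1$. This is a linear system in the coefficients of the $A_{i}$,
with $\prec1$ unknowns and of height $\prec H$. By Lemma~\ref{lem:linear}(i),
we can choose the $A_{i}$ over $K$ with total height $\prec H$. So there are
only $\prec1$ prime ideals at which one of their coefficients has absolute
value greater than $\exp(H/(2B))$.

Let $\p$ be any other prime ideal belonging to $a(t)$. Evaluate the identity
at $x=\xi$ and $z=z(t)$, with $x_{0}$ chosen so that $\phi_{0}=0$. All these
coordinates are units at $\p$, and so
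$\mu\lambda_{\p}(G(z(t)))\geq H/B-H/(2B)$.
\end{proof}

If $Z$ is empty, the assertion follows by taking $G=1$. This settles the case
$e=0$. From now on $Z$ is non-empty, and hence $n\geq2$.

\subsection{A Polynomial of Small Height}

The next lemma is where the codimension of $Z$ matters.

\begin{lemma}
\label{lem:aux}
There is a constant $C_{1}$ such that, for every integer $L\geq B^{C_{1}}$,
some non-zero $G\in K[z]$ of degree at most $L$ vanishes on $Z$ and satisfies
\[
h(G)\leq B^{C_{1}}H/L+C_{1}.
\]
\end{lemma}

\begin{proof}
The implied constants in this proof do not depend on $L$. By B\'{e}zout's
inequality, the degrees of the components of $Z$ have sum at most $\mu$. So $Z$
is defined by polynomials of degree at most $\mu$ (see \cite{Hei}). Since $Z$
has codimension at least two, we can choose two coprime polynomials of degree
at most $\mu$ which vanish on it. The projective closure $Y$ of their affine
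zero set has pure dimension $n-2$ and degree at most $\mu^{2}$.

Choose independent linear forms $\ell_{3},\dots,\ell_{n}$ in $z$ with no common
zero on the part of $Y$ at infinity. We can choose them one at a time, each
avoiding at most $\mu^{2}+1$ proper linear subspaces. Their coefficients may
therefore be taken to be integers of size $\prec1$. Complete them to a basis
with two of the coordinates, $\ell_{1}$ and $\ell_{2}$.

Let $z_{0}$ be the homogenizing coordinate and let $i=1$ or $2$. The map
$(z_{0}:\ell_{i}:\ell_{3}:\dots:\ell_{n})$ sends $Y$ onto a hypersurface of
degree at most $\mu^{2}$ which misses $(0:1:0:\dots:0)$. Raise the affine
equation of this hypersurface to the power $\mu$ and apply
Lemma~\ref{lem:kollar}. We obtain a polynomial
$G_{i}(\ell_{i},\ell_{3},\dots,\ell_{n})$ of total degree $\delta_{i}\prec1$ in
which $\ell_{i}^{\delta_{i}}$ has coefficient $1$, and which is a combination
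of the $\phi_{j}$ with multipliers of degree $\prec1$. These conditions on
$G_{i}$ and the multipliers form a linear system over $K$ with $\prec1$
unknowns and of height $\prec H$. By Lemma~\ref{lem:linear}(i), we may suppose
that $G_{i}$ is defined over $K$ and that $h(G_{i})\prec H$. Both $G_{1}$ and
$G_{2}$ vanish on $Z$.

Divide a polynomial of degree at most $L$ by $G_{1}$ and $G_{2}$. The remainder
is a polynomial in $\ell_{1},\dots,\ell_{n}$ of total degree at most $L$, and
of degree less than $\delta_{i}$ in $\ell_{i}$ for $i=1,2$. It has at most
$\delta_{1}\delta_{2}(L+1)^{n-2}$ coefficients.

We estimate the heights of the remainders of the monomials in $z$. If a
remainder is multiplied by $\ell_{i}$, at most one division step is needed,
because $G_{1}$ does not involve $\ell_{2}$ and $G_{2}$ does not involve
$\ell_{1}$. Measure polynomials by the maximum norm at finite places and by
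the sum norm at infinite places. Multiplying a remainder by a coordinate of
$z$ and dividing again then increases its $v$-adic norm by a factor of at most
$\kappa_{v}$, where $\kappa_{v}\geq1$ and $\sum_{v}\log\kappa_{v}\prec H$. Hence
the list of the remainders of all monomials of degree at most $L$ has height
$\prec LH$.

The condition that $G$ have remainder zero is thus a homogeneous system of
$\prec L^{n-2}$ equations, of height $\prec LH$, in
$\binom{L+n}{n}\gg L^{n}$ unknowns. Lemma~\ref{lem:linear}(ii) provides the
required solution.
\end{proof}

\subsection{Lowering the Rank}

For $G$ as in Lemma~\ref{lem:aux} and $|t|\leq H/L^{2}$, we have
\begin{equation}
\label{eq:liou}
h\bigl(G(z(t))\bigr)\leq(B^{C_{1}}+C_{2})H/L+C_{1}+n\log(L+1),
\end{equation}
where $C_{2}$ is a constant. Choose an integer $L\prec1$ with
$L\geq4B\mu(B^{C_{1}}+C_{2})$. If $H\leq4B\mu(C_{1}+n\log(L+1))$, then only
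$\prec1$ points of $\Z^{s}$ have norm at most $H$, and we apply the case $e=0$
to each of them. We may therefore assume that the right side of
(\ref{eq:liou}) is less than $H/(2B\mu)$.

If $|a(t)|\leq H$, then $|t|\prec H$ by Cramer's rule. So the relevant vectors
$t$ are covered by $\prec1$ cubes of side $H/L^{2}$, and it suffices to treat
one cube. We move the base point to a relevant point of that cube, after which
$|t|\leq H/L^{2}$. Let $G$ be given by Lemma~\ref{lem:aux} for this base
point. Compare Lemma~\ref{lem:small} with (\ref{eq:liou}). Apart from $\prec1$
exceptions, a prime ideal can belong to $a(t)$ only if
\[
G(z(t))=0.
\]

By Lemma~\ref{lem:remond}, the points $z(t)$ satisfying this equation lie in
$\prec1$ translates of subtori on which $G$ vanishes. Consider one such
translate. By the linear independence of characters, the quotient of two
distinct monomials of $G$ is constant on it. Let the exponent vector of this
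quotient be $(m_{1},\dots,m_{e})\neq0$, where $m_{i}\in\Z^{g}$ and
$|m_{i}|\leq L$. The coordinates of $Q$ are multiplicatively independent, so
$\sum t_{i}m_{i}$ takes one value for all $t$ with $z(t)$ in the translate.

These $t$ therefore satisfy a non-trivial linear equation whose homogeneous
part has coefficients of size at most $L$. The corresponding points $a(t)$ lie
in a coset of a group of rank $e-1$ which has a basis of norm at most $B'$,
where $B\leq B'\prec1$. Replacing $B$ by $B'$ only weakens the condition of
belonging, so the inductive hypothesis applies to this coset. This proves
Theorem~\ref{thm:count}. \qed

\section{Relations Between the Terms}

We return to the notation of \S~3, and find ordinary points for two systems of
equations. The first describes a prime ideal dividing many terms.

\begin{lemma}
\label{lem:many}
In Case I there is an integer $R$ such that every point of $\Z^{R}$ with
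distinct coordinates is ordinary for the system
\[
f(xy_{1})=\dots=f(xy_{R})=0\qquad(x,y_{1},\dots,y_{R}\in T).
\]
\end{lemma}

\begin{proof}
Suppose that a point $a$ with distinct coordinates lies in a coset of rank $e$
which is not thin. Write (\ref{eq:subst}) as $y_{j}=Q^{a_{j}}z^{m_{j}}$ with
$m_{j}\in\Z^{e}$. The zero set of the system in $T\times T^{e}$ has a component
$I$ whose projection to $T^{e}$ has codimension at most one. So $I$ has
codimension at most $g+1$, and no two independent characters of $T^{e}$ are
both constant on $I$.

Let $\rho$ be the rank of the vectors $(1,m_{j})$. For $\rho$ indices $j$ with
independent vectors, the maps $xy_{j}$ define a translate of a surjective
homomorphism $T\times T^{e}\to T^{\rho}$. The inverse image of $D^{\rho}$ has
codimension $\rho$ and contains $I$. Hence $\rho\leq g+1$.

Now let $(x,z)$ be the generic point of $I$. The points $X_{j}=xy_{j}$ lie on
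$D$ and generate a group of rank at most $\rho+1\leq g+2$. Split each equation
$f(X_{j})=0$ into minimal vanishing subsums. Record the resulting partition of
the terms of $f$, and the ratios of the terms within each subsum. By
Lemma~\ref{lem:ess}(i), the number of possible records is bounded in terms of
$f$. If $R$ exceeds this bound, two indices $i\neq j$ have the same record.

Let $\Xi$ be the group of characters of $T$ generated by the quotients of
monomials in a common part of this partition. Every character in $\Xi$ is
trivial at $X_{i}/X_{j}$, and $D$ contains the translate by $X_{j}$ of the
common kernel of $\Xi$. In Case I the irreducible hypersurface $D$ is not a
translate of a subtorus, so $\Xi$ has rank at least two. Thus there are
independent characters $\chi_{1},\chi_{2}$ of $T$ with
\[
\chi_{1}\bigl(Q^{a_{i}-a_{j}}z^{m_{i}-m_{j}}\bigr)
=\chi_{2}\bigl(Q^{a_{i}-a_{j}}z^{m_{i}-m_{j}}\bigr)=1 .
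\]
If $m_{i}\neq m_{j}$, two independent characters of $T^{e}$ are constant on
$I$. If $m_{i}=m_{j}$, then $Q^{a_{i}-a_{j}}$ lies in a proper algebraic
subgroup. Both are impossible.
\end{proof}

The second system describes conjugate prime ideals dividing two terms. Let
$\sigma\in\mathrm{Gal}(K/\Q)$. Since the $u_{n}$ are rational, $\sigma$ permutes
the $\al_{i}$ and so preserves $\Gamma$. The coordinate ring of $T$ is the
group ring $K[\Gamma]$, and we let $\sigma$ act on it through both $K$ and
$\Gamma$. Then
\[
(\sigma f)(Q^{n})=\sigma\bigl(f(Q^{n})\bigr).
\]
This action commutes with the power maps $[a]:X\mapsto X^{a}$ and with
translation by $Q$. We write $D^{\sigma}$ for the zero set of $\sigma f$.

\begin{lemma}
\label{lem:two}
In Case III assume that $\sigma\be\neq\be^{\pm1}$. If $n_{0}$ is large enough,
every point $(n,m)$ with $n\neq m$ and $n,m\geq n_{0}$ is ordinary for the
system
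\[
f(y_{1})=(\sigma f)(y_{2})=0 .
\]
\end{lemma}

\begin{proof}
Cosets of rank two are clearly thin, and so is the single point $(n,m)$,
because $f(Q^{n})\neq0$. Suppose that $(n,m)+\Z(a,b)$ is not thin. Then
$ab\neq0$, since $f(Q^{n})f(Q^{m})\neq0$, and we may assume that $a>0$ and
that $a$ and $b$ are coprime. There is an irreducible hypersurface
$W\subset T$ with $Q^{n}[a]W=D$ and $Q^{m}[b]W=D^{\sigma}$. Hence
\begin{equation}
\label{eq:rel}
[a]D^{\sigma}=Q^{\kappa}[b]D,\qquad\kappa=am-bn .
\end{equation}
When $f=\chi-\ga$, the two sides of (\ref{eq:rel}) are translates of the
kernels of $\sigma\chi$ and $\chi$, so that $\sigma\be=\be^{\pm1}$. This
disposes of Case III.

Applying $\sigma$ repeatedly to (\ref{eq:rel}), we find for every positive
multiple $j$ of $d$ that
\begin{equation}
\label{eq:iter}
[a^{j}]D=Q^{\kappa_{j}}[b^{j}]D,\qquad
\kappa_{j}=\kappa\,(a^{j-1}+a^{j-2}b+\dots+b^{j-1}).
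\end{equation}
We claim that $a=|b|$. In Case II, (\ref{eq:iter}) says that
$\ga^{a^{j}}=\be^{\kappa_{j}}\ga^{b^{j}}$, and the claim follows.

In Case I, let $\rho\geq2$ be the dimension of the Newton polytope of $f$. The
stabilizer of $D$ has dimension $g-\rho$. So, for an integer $A\neq0$, the
number of distinct translates of $D$ by $A$-torsion points is
$\asymp|A|^{\rho}$. Their union is the inverse image of $[A]D$ under $[A]$. It
follows that the Newton polytope of the equation of $[A]D$ has diameter
$\asymp|A|^{\rho-1}$. Translation does not change this diameter, and letting
$j\to\infty$ in (\ref{eq:iter}) proves the claim.

Thus $a=1$ and $b=\pm1$. No $Q^{i}$ with $i\neq0$ stabilizes a hypersurface. If
$b=1$, then (\ref{eq:iter}) gives $\kappa=0$, that is, $n=m$. If $b=-1$, then
(\ref{eq:rel}) holds for at most one value of $\kappa=n+m$, and we exclude this
value by enlarging $n_{0}$.
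\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Terms Which Are $S$-Units}

Each subsequence $(u_{wn+j})$ is a simple non-degenerate recurrence, and the
quotients of its roots generate the torsion-free group $\Gamma^{w}$. So it is
enough to prove (i) when $w=1$.

Let $B\geq8d$. Take $R$ from Lemma~\ref{lem:many} in Case I, and put $R=2$
otherwise. We consider rational primes $p$ not lying below $\Sigma$, and
indices in $[n_{0},N]$. We call $p$ {\it exceptional} if one of the following
holds.

\smallskip
(a) There are prime ideals $\p,\p'$ above $p$ and indices $n\neq m$ with
$\nu_{\p}(n)\geq N/B$ and $\nu_{\p'}(m)\geq N/B$.

(b) There are a prime ideal $\p$ above $p$ and a number $t=2^{j}$ in
$[1/(4d),N/B]$, with $j\in\Z$, such that some interval of length $Bt$ contains
$R$ indices $n$ with $\nu_{\p}(n)\geq t$.
\smallskip

We show that there are $O(B^{C_{3}}\log N)$ exceptional primes, for a constant
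$C_{3}\geq1$.

In (a), choose $\sigma$ with $\sigma\p'=\p$. Then $\lambda_{\p}$ is at least
$N/B$ at both $f(Q^{n})$ and $(\sigma f)(Q^{m})$. If we were in Case III with
$\sigma\be=\be^{\pm1}$, then $\be$ would have the same order modulo $\p$ and
$\p'$, and Lemma~\ref{lem:weights}(iii) would give $n=m$. So
Lemma~\ref{lem:two} applies, and Theorem~\ref{thm:count} with $H=N$ leaves
$B^{O(1)}$ possibilities for $p$.

In (b), fix one of the $O(\log N)$ values of $t$, put $H=Bt\geq2$, and let the
indices be $n_{1}<\dots<n_{R}$. In Case I we use the system of
Lemma~\ref{lem:many}. Taking $\xi=Q^{n_{1}}$, we see that $\p$ belongs to
$(0,n_{2}-n_{1},\dots,n_{R}-n_{1})$.

In Case II put $a=n_{2}-n_{1}$. A power of $\p$ which divides both
$\be^{n_{1}}-\ga$ and $\be^{n_{2}}-\ga$ also divides $\be^{a}-1$ and
$\ga^{a}-1$. Here we use the point $(\be,\ga)\in\Gm^{2}$ in place of $Q$, with
$s=1$, no variable $x$, and the two equations defining $(1,1)$. Every non-zero
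integer is ordinary for this system, and $\p$ belongs to $a$.

In both cases Theorem~\ref{thm:count} leaves $B^{O(1)}$ possibilities for $p$.
In Case III, (b) cannot occur, by Lemma~\ref{lem:weights}(iii). This proves the
bound for the number of exceptional primes.

Now suppose that $p$ is not exceptional, and let $\p$ lie above it. For each
$t$ as in (b), at most $R(1+N/(Bt))\leq2RN/(Bt)$ indices have
$\nu_{\p}(n)\geq t$. Every non-zero value of $\nu_{\p}(n)$ below $N/B$ lies in
$[t,2t)$ for one such $t$. Moreover, since (a) fails, there is at most one
index $n_{p}$ at which any of the $\nu_{\p}$ with $\p\mid p$ reaches $N/B$.
Therefore
\begin{equation}
\label{eq:rest}
\sum_{n\neq n_{p}}\ \sum_{\p\mid p}\nu_{\p}(n)\ll\frac{N\log N}{B}.
\end{equation}

Let $\mathcal{A}$ be the set of $n\in[M,N]$ with $n\geq n_{0}$ for which $u_{n}$
is an $S$-unit and the lower bound of Lemma~\ref{lem:weights}(i) holds. It
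omits $O(N/M)$ of the indices we wish to count. For $n\in\mathcal{A}$, every
$\p$ with $\nu_{\p}(n)>0$ lies above a prime of $S$. Hence
\[
|\mathcal{A}|=\sum_{p\in S}\ \sum_{n\in\mathcal{A}}\frac{1}{\nu(n)}
\sum_{\p\mid p}\nu_{\p}(n).
\]
If $p$ is not exceptional, the index $n_{p}$ contributes at most $1$, and we use
(\ref{eq:rest}) for the other indices. If $p$ is exceptional, we use
Lemma~\ref{lem:weights}(ii). Since $\nu(n)\gg M/\log N$, we obtain
\[
|\mathcal{A}|\leq|S|+O\left(\frac{N}{M}(\log N)^{3}
\left(\frac{|S|}{B}+B^{C_{3}}\right)\right).
\]
The choice $B=8d\,|S|^{1/(C_{3}+1)}$ proves (i), with exponent
$c_{0}=1/(C_{3}+1)$ in place of $c$.

\subsection{Primitive Divisors and Greatest Prime Factors}

Let $N$ be large. Let $\mathcal{A}$ be any set of indices $n\leq N$ with
$u_{n}\neq0$, and let $S$ be the set of primes dividing the corresponding
terms. We claim that
\begin{equation}
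\label{eq:hall}
|\mathcal{A}|\leq w|S|+O\bigl(N^{1-c_{0}/3}\bigr).
\end{equation}
This is trivial if $|S|\geq N$. Otherwise it follows from (i) with
$M=N^{1-c_{0}/2}$, after adding one prime to $S$ if $S$ is empty.

Take $w$ copies of every prime, and join $n$ to all copies of the primes
dividing $u_{n}$. By (\ref{eq:hall}) and the defect form of Hall's marriage
theorem, there is a matching which covers all but $O(N^{1-c_{0}/3})$ of the
indices. Only $O(1)$ terms vanish, so the matching uses at least
$N/w-O(N^{1-c_{0}/3})$ different primes. Each of them is a primitive divisor of
one of the first $N$ terms. This proves (ii), and we may take $c=c_{0}/3$ in
both (i) and (ii).

Finally, fix $\varepsilon>0$. By (\ref{eq:hall}) and the prime number theorem,
at most $(w\varepsilon+o(1))N$ indices $n\leq N$ satisfy
$P(u_{n})\leq\varepsilon N\log N$. Since $\psi(n)\geq1/\varepsilon$ for all
large $n$, the set of $n$ with $P(u_{n})\leq n\log n/\psi(n)$ has upper density
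at most $w\varepsilon$. As $\varepsilon$ is arbitrary, (iii) follows. \qed

\end{document}
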